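# Amalgamation of rank functions and the derived Cohn–Schofield theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that rank functions on stable ∞-categories have the amalgamation property. We deduce that every rank function on a dg category over a field is the dimension function of a dg functor to 1-periodic complexes. The coefficients form a division ring if the rank function is integral, and a von Neumann continuous ring in general. The functor is unique up to derived extension of scalars. Over an arbitrary commutative ring spectrum, the only obstruction to realisation is a Künneth formula. This answers a question of Chuang and Lazarev and, over a field, one of Conde, Gorsky, Marks and Zvonareva. For ordinary rings, we deduce that every Sylvester rank function on an algebra over a field is regular, and that compatible Sylvester rank functions extend to every amalgamated coproduct.

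## 1. Introduction

### 1.1. The problem and previous results

A *Sylvester rank function* on a ring $R$ assigns a number $\operatorname{rk}A\ge0$ to each matrix over $R$, subject to
$$\operatorname{rk}1=1,\qquad \operatorname{rk}(AB)\le\min(\operatorname{rk}A,\operatorname{rk}B),\qquad \operatorname{rk}\begin{pmatrix}A&C\\0&B\end{pmatrix}\ge \operatorname{rk}A+\operatorname{rk}B,$$
with equality in the last condition when $C=0$.

By Cohn and Malcolmson [Co, Ma], the integer-valued ones classify homomorphisms to division rings. For an algebra over a field, Schofield proved that those with values in some $\frac1n\mathbb Z$ classify homomorphisms to simple artinian rings, up to common extension [Sc, Theorem 7.12].

A Sylvester rank function is *regular* if it is pulled back from a von Neumann regular ring. The real-valued counterpart of Schofield's theorem is the question whether every Sylvester rank function on an algebra over a field is regular; see [JZ1, §5]. The regular ones form a closed convex set [JZ2, Proposition 5.9], and the answer is known for particular rings; see for example [JL]. To our knowledge the general case was open.

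Chuang and Lazarev [CL] introduced rank functions on triangulated categories in order to derive the Cohn–Schofield theory. A *rank function* is a function $\rho\ge0$ on objects that is additive, is invariant under $\Sigma$, and satisfies $\rho(Y)\le\rho(X)+\rho(Z)$ for every triangle $X\to Y\to Z\to\Sigma X$. The rank of a morphism $f\colon X\to Y$ is
$$\rho(f)=\tfrac12\bigl(\rho(X)+\rho(Y)-\rho(\operatorname{cone}f)\bigr).$$
We call $\rho$ *integral* if all $\rho(f)$ are integers. The basic example is the dimension on a *simple* triangulated category, that is, on finite-dimensional graded vector spaces over a graded division ring.

Chuang and Lazarev classified simple Verdier quotients by "localizing prime" rank functions [CL, Theorem 6.4]. Of general exact functors to simple categories they write: "It is an open question to which extent such functors are captured by rank functions."

Conde, Gorsky, Marks and Zvonareva [CGMZ] identified rank functions with additive functions on the abelianisation and described integral ones by endolengths. They also extended the classification to "exact basic" rank functions and locally finite quotients. These quotient theorems do not reach all integral rank functions, even on the cluster category of type $A_3$ [CGMZ, §6]. For real values, they ask which categories have a *morphism-faithful* rank function, one with $\rho(f)>0$ for all $f\neq0$, and how to describe all such functions [CGMZ, Remark 4.16].

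### 1.2. Results

Fix an $\mathbb E_\infty$-ring $\Lambda$, for instance a field, $\mathbb Z$, or the sphere spectrum.

A *$\Lambda$-category* is a small, idempotent-complete, $\Lambda$-linear stable ∞-category. Functors between them are exact and $\Lambda$-linear, and algebras are associative $\Lambda$-algebras. Over a field, this is the Morita theory of dg categories and dg algebras [LC].

A *ranked category* is a $\Lambda$-category $\mathcal C$ with a rank function on its homotopy category $h\mathcal C$. An *isometry* is a functor preserving ranks; it need not be full or faithful.

**Theorem A (amalgamation).** *Let $\Phi_i\colon(\mathcal C,\rho)\to(\mathcal D_i,\rho_i)$, for $i=1,2$, be isometries. There are a ranked category $(\mathcal D,\rho')$ and isometries $\Psi_i\colon\mathcal D_i\to\mathcal D$ with $\Psi_1\Phi_1\simeq\Psi_2\Phi_2$. If $\rho_1$ and $\rho_2$ are integral, so is $\rho'$.*

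We next describe the targets of our realisations.

A *dimension ring* is a von Neumann regular ring $U$ with an additive function $\dim\ge0$ on finitely generated projective modules such that $\dim U=1$, and $P$ is isomorphic to a summand of $Q$ whenever $\dim P\le\dim Q$. The main examples are the simple regular rings that are complete in a rank metric [Go, Chapters 8, 9, 19]. These are von Neumann's irreducible continuous rings. We call them *continuous rings*; they include all division rings.

- A *factor* is an algebra $E$ such that $\pi_0E$ is a dimension ring and $\pi_*E$ has a unit of degree 1. For $X\in\operatorname{Perf}(E)$, put $\dim X=\dim\pi_0X$.
- A *division algebra* is an algebra $E$ such that $\pi_*E$ is a graded division ring. Put $\dim X=\dim_{\pi_*E}\pi_*X$.

A *characteristic* is an integral rank function $\kappa$ on $\operatorname{Perf}(\Lambda)$ with $\kappa(\Lambda)=1$ and $\kappa(F\otimes F')=\kappa(F)\kappa(F')$. A rank function $\rho$ on $\mathcal C$ *has characteristic $\kappa$* if it satisfies the Künneth formula
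$$\rho(F\otimes X)=\kappa(F)\,\rho(X)\qquad(F\in\operatorname{Perf}(\Lambda),\ X\in\mathcal C).\tag{1}$$
Over a field, (1) always holds, with $\kappa$ the total dimension.

**Theorem B (derived Cohn–Schofield theorem).** *Let $\rho\ne0$ be a rank function on a $\Lambda$-category $\mathcal C$.*

1. *There are a factor $E$ and a functor $\Phi\colon\mathcal C\to\operatorname{Perf}(E)$ with $\rho=\dim\circ\,\Phi$ if and only if $\rho$ has a characteristic.*
2. *There is such a functor with $E$ a division algebra if and only if $\rho$ is integral and has a characteristic.*
3. *Let $\Phi_i\colon\mathcal C\to\operatorname{Perf}(E_i)$ be two nonzero functors, where each $E_i$ is a factor or a division algebra. They induce the same rank function if and only if they become equivalent after base change along algebra maps $E_1\to E\leftarrow E_2$ to a factor $E$. If both $E_i$ are division algebras, $E$ can be chosen to be one too.*

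Over the sphere spectrum the characteristics are exactly those given by Morava K-theories (Corollary 5.3). Thus Theorem B decides realisability for every rank function on every small stable ∞-category.

Over a field, ordinary rings suffice as coefficients. Write $U[u^{\pm1}]$ for the Laurent polynomial ring over $U$, with $u$ central of degree 1 and with zero differential.

**Theorem C.** *Every rank function $\rho$ on a pretriangulated dg category $\mathcal C$ over a field $k$ has the form*
$$\rho(X)=\dim_U H_0(\Phi X),$$
*where the $k$-algebra $U$ is a continuous ring and $\Phi\colon\mathcal C\to\operatorname{Perf}(U[u^{\pm1}])$ is a dg quasi-functor. One can take $U$ to be a division ring if and only if $\rho$ is integral.*

This applies, for example, to the mass function of any Bridgeland stability condition on such a category.

**Theorem D (Sylvester rank functions).**

1. *Every Sylvester rank function on an algebra over a field is regular. It is induced by a homomorphism to a continuous ring.*
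2. *On an arbitrary ring, $\operatorname{rk}$ is regular if and only if $\operatorname{rk}(p)=\operatorname{rk}(p^2)$ for every prime number $p$.*
3. *Let $S_1\leftarrow R\to S_2$ be arbitrary ring homomorphisms. Any Sylvester rank functions on $S_1$ and $S_2$ that agree on $R$ have a common extension to $S_1\amalg_RS_2$.*

Finally, enhancements can be dropped if one asks only for triangulated functors. Consider the following condition, which is automatic for a category linear over a field:

$(*)$ either there is a prime $p$ with $\rho(p\cdot1_X)=0$ for all $X$, or $\rho(n\cdot 1_X)=\rho(X)$ for all $X$ and all $n\ge1$.

Call two triangulated functors to simple categories *equivalent* if they become isomorphic after composition with dimension-preserving triangulated functors to a common simple category.

**Theorem E.** *Let $\mathcal T$ be any essentially small triangulated category.*

1. *The assignment $\Phi\mapsto\dim\circ\,\Phi$ is a bijection from equivalence classes of nonzero triangulated functors from $\mathcal T$ to simple categories onto the nonzero integral rank functions satisfying $(*)$.*
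2. *A rank function is induced by a triangulated functor to $h\operatorname{Perf}(U[u^{\pm1}])$, for some continuous ring $U$, if and only if it satisfies $(*)$.*

Theorems B and E answer the question of Chuang and Lazarev, with and without enhancements.

Theorem E also answers the question of [CGMZ] over a field. The dimension on $h\operatorname{Perf}(U[u^{\pm1}])\simeq\operatorname{proj}U$ is morphism-faithful. Hence the morphism-faithful rank functions on $\mathcal T$ are precisely its pullbacks along faithful triangulated functors, and one exists precisely when such a functor does.

### 1.3. Sources of the method

The key step is Lemma 3.1, which turns a *difference* of rank functions into a rank function. Its formula is suggested by those for generic homomorphism spaces [CB] and noncommutative rank [FR]. It is also analogous to the triangle inequality for mass [Ik].

We apply it to a triangular gluing. Constructing coproducts by localising triangular rings goes back to Schofield [Sc], and the stable version is due to Land and Tamme [LT]. Step 3 of the proof of Theorem A is a stable analogue of Herzog's criterion for the vanishing of a tensor [He]. Section 5 follows the familiar construction of existentially closed structures.

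## 2. Preliminaries

Regard a triangulated category $\mathcal T$ as a full subcategory of the abelian category $\operatorname{mod}\mathcal T$ of finitely presented functors. Triangles become long exact sequences, and triangulated functors extend to exact functors.

Every object of $\operatorname{mod}\mathcal T$ is the image of a morphism of $\mathcal T$. In particular, the quotients of $X\in\mathcal T$ are the images of the morphisms $X\to Y$ in $\mathcal T$.

**(P1)** By [CGMZ, Theorem A], the formula $\rho(\operatorname{im}f)=\rho(f)$ identifies rank functions with the nonnegative, $\Sigma$-invariant functions on $\operatorname{mod}\mathcal T$ that are additive on short exact sequences. Consequently, ranks of morphisms satisfy the Sylvester axioms apart from normalisation [CGMZ, Remark 3.12]. If $\rho(G)=1$, we obtain a Sylvester rank function on $\operatorname{End}_{\mathcal T}(G)$. We write $\mathcal A_\rho$ for the Serre quotient of $\operatorname{mod}\mathcal T$ by the objects of rank zero.

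**(P2)** Suppose $G$ generates $\mathcal T$ as a thick subcategory. Then every object of $\operatorname{mod}\mathcal T$ has a finite filtration whose factors are subquotients of shifts of $G$. Indeed, the objects with such a filtration form a $\Sigma$-stable Serre subcategory containing $G$. Hence $\rho$ is determined by the ranks of the morphisms $G\to Z$, and is integral if these are integers.

**(P3)** A rank function extends uniquely to the idempotent completion, since this does not change $\operatorname{mod}\mathcal T$. It descends to the Verdier quotient by the objects of rank zero, since a morphism whose cone has rank zero joins objects of equal rank. Compatible rank functions on a filtered system give one on its colimit. All three operations preserve integrality.

Formula (1) for objects implies $\rho(F\otimes f)=\kappa(F)\rho(f)$ for morphisms $f$, in particular for idempotents. So the operations in (P3) also preserve having characteristic $\kappa$.

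We use the following standard facts [HSS, §§4–5; Lu, §7.1.2].

- Idempotent-completed Verdier quotients and filtered colimits of $\Lambda$-categories are $\Lambda$-categories, with the expected homotopy categories.
- The Ind-extension of a functor has a colimit-preserving right adjoint, and the adjunction is $\Lambda$-linear.
- A $\Lambda$-category with generator $G$ is $\operatorname{Perf}(\operatorname{End}G)$.
- A functor $\operatorname{Perf}(E)\to\operatorname{Perf}(E')$ taking $E$ to $E'$ is base change along an algebra map.

## 3. Amalgamation

**Lemma 3.1.** *Let $\rho_+$ and $\rho_-$ be rank functions on a triangulated category $\mathcal T$, and let $\chi=\rho_+-\rho_-$. Put*
$$d(X)=\sup\{\chi(\varphi)\mid\varphi\colon X\to X'\text{ in }\mathcal T\},\qquad m(X)=2d(X)-\chi(X).$$
*Then $m$ is a rank function. It is integral if $\rho_+$ and $\rho_-$ are.*

*Proof.* By (P1), $\chi$ is additive on $\operatorname{mod}\mathcal T$, and $d(X)$ is the supremum of $\chi$ over the quotients of $X$. We have
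$$\max(0,\chi(X))\le d(X)\le\rho_+(X),$$
so $m$ is finite and nonnegative. It is clearly $\Sigma$-invariant.

Let $X\xrightarrow fY\xrightarrow gZ\xrightarrow h\Sigma X$ be a triangle, and let $N\subseteq Y$ be a subobject in $\operatorname{mod}\mathcal T$. There are exact sequences
$$0\to X/f^{-1}N\to Y/N\to gY/gN\to0,$$
$$0\to gY/gN\to Z/gN\to\operatorname{im}h\to0.$$
Thus
$$\chi(Y/N)=\chi(X/f^{-1}N)+\chi(Z/gN)-\chi(h).$$
Taking the supremum over $N$ gives
$$d(Y)\le d(X)+d(Z)-\chi(h).$$
Since $2\chi(h)=\chi(X)+\chi(Z)-\chi(Y)$, this says exactly that $m(Y)\le m(X)+m(Z)$.

In particular $m(X\oplus Z)\le m(X)+m(Z)$. Direct sums of morphisms give $d(X\oplus Z)\ge d(X)+d(Z)$, so $m$ is additive.

Finally, $m(f)=d(X)+d(Y)-d(Z)-\chi(f)$. This is an integer when $\chi$ is integer-valued. ∎

**Proof of Theorem A.**

*Step 1: gluing.* Extend $\Phi_1$ and $\Phi_2$ to Ind-categories, and let $R$ be the right adjoint of $\Phi_2$. Put
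$$T=\Phi_1R\colon\mathcal D_2\to\operatorname{Ind}\mathcal D_1.$$
Let $\mathcal G$ be the oriented fibre product whose objects are the triples
$$(A,B,\alpha),\qquad A\in\mathcal D_1,\quad B\in\mathcal D_2,\quad\alpha\colon A\to TB.$$
It is a $\Lambda$-category [LT, §2.1], with projections $p_i\colon\mathcal G\to\mathcal D_i$. Define functors into $\mathcal G$ by
$$i_1A=(A,0,0),\qquad i_2B=(0,B,0),\qquad\Delta X=(\Phi_1X,\Phi_2X,\eta_X),$$
where $\eta_X$ is $\Phi_1$ applied to the unit $X\to R\Phi_2X$. There is a fibre sequence of functors
$$i_2\Phi_2\to\Delta\to i_1\Phi_1.\tag{2}$$

*Step 2: a rank function on $\mathcal G$.* Apply Lemma 3.1 to $\chi=\rho_2p_2-\rho_1p_1$.

Every morphism out of $i_1A$ has $\chi\le0$. Hence $d(i_1A)=0$ and $m(i_1A)=\rho_1(A)$.

Every morphism out of $i_2B$ has $\chi\le\rho_2(B)$, with equality for the identity. Hence $m(i_2B)=\rho_2(B)$.

*Step 3: $m(\Delta X)=0$.* A morphism $\varphi\colon\Delta X\to(A,B,\alpha)$ has components $a\colon\Phi_1X\to A$ and $b\colon\Phi_2X\to B$. They satisfy
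$$\alpha a=T(b)\eta_X=\Phi_1(b^\flat),$$
where $b^\flat\colon X\to RB$ is adjoint to $b$. Let $w\colon W\to\Phi_1X$ be the fibre of $a$. Then $\Phi_1(b^\flat)w=0$.

Write $RB$ as a filtered colimit of objects of $\mathcal C$. Since $X$ and $W$ are compact, $b^\flat$ factors through a morphism $e\colon X\to Y$ of $\mathcal C$ with $\Phi_1(e)w=0$. It follows that $\Phi_1(e)$ factors through $a$. By adjunction, $b$ factors through $\Phi_2(e)$. Therefore
$$\rho_2(b)\le\rho_2(\Phi_2e)=\rho(e)=\rho_1(\Phi_1e)\le\rho_1(a).$$
So $\chi(\varphi)\le0$ for all $\varphi$, and $d(\Delta X)=0$. Also $\chi(\Delta X)=0$, so $m(\Delta X)=0$.

*Step 4: the quotient.* Let $q\colon\mathcal G\to\mathcal D$ be the idempotent-completed quotient by the objects with $m=0$. Let $\rho'$ be the rank function induced by $m$. By Step 2, the functors $\Psi_1=\Sigma^{-1}qi_1$ and $\Psi_2=qi_2$ are isometries. By Step 3, $q\Delta=0$, so (2) gives $\Psi_1\Phi_1\simeq\Psi_2\Phi_2$.

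Integrality follows from Lemma 3.1 and (P3). ∎

**Corollary 3.2.** *Suppose that two functors $\Phi_1,\Phi_2\colon\mathcal C\to(\mathcal D,\rho)$ induce the same rank function on $\mathcal C$. Then there is an isometry $\Psi\colon\mathcal D\to\mathcal D'$ with $\Psi\Phi_1\simeq\Psi\Phi_2$. If $\rho$ is integral, so is the rank function on $\mathcal D'$.*

*Proof.* Amalgamate the two functors out of $\mathcal C\times\mathcal C$ given by $(X,Y)\mapsto\Phi_1X\oplus\Phi_2Y\in\mathcal D$ and $(X,Y)\mapsto X\oplus Y\in\mathcal C$. ∎

## 4. Rank functions with a characteristic

Fix a characteristic $\kappa$. Over a field, Lemmas 4.2 and 4.3 below are immediate from linear algebra.

**Lemma 4.1.** *Every $M\in\mathcal A_\kappa$ has a composition series of length $\kappa(M)$ whose factors are shifts of $\Lambda$. If $(\mathcal C,\rho)$ has characteristic $\kappa$, each $X\in\mathcal C$ induces an exact functor $-\otimes X\colon\mathcal A_\kappa\to\mathcal A_\rho$, naturally in $X$.*

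*Proof.* On nonzero objects of $\mathcal A_\kappa$, the function $\kappa$ takes positive integer values. So $\Lambda$ is simple there, and the first assertion follows from (P2).

By (1), $\rho(\varphi\otimes X)=\kappa(\varphi)\rho(X)$ for every morphism $\varphi$ of $\operatorname{Perf}(\Lambda)$. Hence the exact extension of $-\otimes X$ to abelianisations preserves objects of rank zero, and it descends to the Serre quotients. ∎

**Lemma 4.2.** *If $\rho_1$ and $\rho_2$ in Theorem A have characteristic $\kappa$, so does the rank function $\rho'$ constructed in its proof.*

*Proof.* The function $\chi$ satisfies (1), so it suffices to show that $d(F\otimes X)=\kappa(F)d(X)$ for $X\in\mathcal G$. The inequality $\ge$ follows from $\chi(F\otimes\varphi)=\kappa(F)\chi(\varphi)$.

For the converse, put $\sigma=\rho_1p_1+\rho_2p_2$. This has characteristic $\kappa$, and $\chi$ descends to $\mathcal A_\sigma$. Define $d$ on $\mathcal A_\sigma$ as the supremum of $\chi$ over quotients. This agrees with the earlier definition on $\mathcal G$, because subobjects lift along a Serre quotient.

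The function $d$ is subadditive on short exact sequences, since a quotient of an extension is an extension of quotients. By Lemma 4.1, $F\otimes X$ has a filtration in $\mathcal A_\sigma$ with $\kappa(F)$ factors, each a shift of $X$. Thus $d(F\otimes X)\le\kappa(F)d(X)$. ∎

A morphism $f\colon X\to Y$ in a $\Lambda$-category $\mathcal C$ defines a functor
$$\Gamma_f\colon\operatorname{Fun}(\Delta^1,\operatorname{Perf}\Lambda)\to\mathcal C,\qquad(\varphi\colon F\to F')\longmapsto(F'\otimes X)\amalg_{F\otimes X}(F\otimes Y).$$
It sends the canonical morphism $(0\to\Lambda)\to(\Lambda=\Lambda)$ to $f$.

**Lemma 4.3.** *If $\rho$ has characteristic $\kappa$, then $\rho\circ\Gamma_f$ depends only on $\kappa$ and the three numbers $\rho(X)$, $\rho(Y)$, $\rho(f)$.*

*Proof.* Put $c=\rho(X)-\rho(f)$. For $M\in\mathcal A_\kappa$, put
$$n(M)=\rho\bigl(\ker(M\otimes f)\bigr).$$
By the snake lemma, $n$ is subadditive on short exact sequences. Lemma 4.1 therefore gives $n(M)\le\kappa(M)c$.

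By (1), equality holds for $F\in\operatorname{Perf}(\Lambda)$. It then holds for every subobject $M\subseteq F$, since
$$\kappa(F)c=n(F)\le n(M)+n(F/M)\le\kappa(M)c+\kappa(F/M)c.$$

Now $\Gamma_f(\varphi)$ is the cone of
$$\theta=(\varphi\otimes X,\,-F\otimes f)\colon F\otimes X\to(F'\otimes X)\oplus(F\otimes Y).$$
Let $M=\ker\varphi$ in $\mathcal A_\kappa$. By exactness, $\ker\theta=\ker(M\otimes f)$ in $\mathcal A_\rho$. Hence
$$\rho(\theta)=\kappa(F)\rho(X)-\kappa(M)c.$$
Together with (1), this determines the rank of the cone. ∎

## 5. Realisation

Call a morphism *split* if it is isomorphic to a composite $X'\oplus I\to I\to I\oplus Y'$ of a projection and an inclusion.

We first record that the dimension on a dimension ring $U$ is unique:

> (3) Every nonnegative additive function $\delta$ on $\operatorname{proj}U$ equals $\delta(U)\cdot\dim$.

Indeed, if $\dim P\le r/s$, then $P^s$ is a summand of $U^r$, so $\delta(P)\le\frac rs\delta(U)$. The opposite bound is proved in the same way.

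**Lemma 5.1.** *Let $E$ be a factor or a division algebra.*

1. *Every morphism of $\operatorname{Perf}(E)$ is split. The function $\dim$ is a morphism-faithful rank function, and every rank function is a multiple of it.*
2. *The function $\dim$ is integral if and only if $E$ is a division algebra.*
3. *The function $\dim$ has a characteristic.*

*Proof.* For a division algebra, part 1 and integrality are graded linear algebra.

Let $E$ be a factor and let $U=\pi_0E$. The summands of the modules $E^n$ form a category equivalent to $\operatorname{proj}U$. Since $U$ is regular, all its morphisms are split. Since also $\Sigma E\simeq E$, it is closed under shifts and cones, so it is all of $h\operatorname{Perf}(E)$.

Now (3) gives the $\Sigma$-invariance and the uniqueness of $\dim$, and splitness gives the triangle inequality. An object of dimension zero is a summand of $0$, so $\dim$ is morphism-faithful. If $\dim$ is integral, every nonzero morphism $\Sigma^nE\to E$ has rank 1 and is therefore invertible. This proves parts 1 and 2.

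For part 3, put $\kappa(F)=\dim(F\otimes E)$. For fixed $F$, the function $X\mapsto\dim(F\otimes X)$ is a rank function. By part 1 it equals $\kappa(F)\dim X$. This gives (1) and the multiplicativity of $\kappa$.

It remains to show that $\kappa$ is integral when $E$ is a factor. Let $z\colon\Lambda\to F$ have $\kappa(z)<1$. Then the split morphism $z\otimes E$ kills a nonzero summand $I$ of $E$, and naturality gives $z\otimes I=0$. But $E$ is a summand of some $I^n$, so $z\otimes E=0$. Thus $\kappa(z)\in\{0,1\}$ for every $z$, and (P2) applies. ∎

**Proposition 5.2.** *Every ranked category $(\mathcal C,\rho)$ of characteristic $\kappa$ admits an isometry to $(\operatorname{Perf}(E),\dim)$ for some factor $E$. If $\rho$ is integral, the factor $E$ can be chosen to be a division algebra.*

*Proof.* Replacing $\mathcal C$ by $\mathcal C\times\operatorname{Perf}(\Lambda)$, ranked by $\rho+\kappa$, we may assume that there is an object $G$ of rank 1.

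Given weights $w_i\ge0$, the function $(F_i)\mapsto\sum w_i\kappa(F_i)$ is a rank function of characteristic $\kappa$ on $\operatorname{Perf}(\Lambda)^n$. We use these in two operations.

*(a) Splitting a given morphism $f\colon X\to Y$.* Give $\operatorname{Perf}(\Lambda)^3$ the weights
$$\rho(X)-\rho(f),\qquad\rho(f),\qquad\rho(Y)-\rho(f).$$
Let $f_0\colon(\Lambda,\Lambda,0)\to(0,\Lambda,\Lambda)$ be the identity in the middle coordinate. By Lemma 4.3, $\Gamma_f$ and $\Gamma_{f_0}$ induce the same rank function. Amalgamate them by Theorem A. In the amalgam, $f$ becomes isomorphic to the image of $f_0$, which is split.

*(b) Making $X$ a summand of $Y$ when $\rho(X)\le\rho(Y)$.* Amalgamate the functors out of $\operatorname{Perf}(\Lambda)^2$ given by
$$(F,F')\mapsto(F\otimes X)\oplus(F'\otimes Y)\in\mathcal C,\qquad(F,F')\mapsto(F\oplus F',F')\in\operatorname{Perf}(\Lambda)^2.$$
Here the second target has weights $\rho(X)$ and $\rho(Y)-\rho(X)$, so the two induced rank functions agree. In the amalgam, $X$ and $Y$ become the images of $(\Lambda,0)$ and $(\Lambda,\Lambda)$.

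Each operation is an isometry. It preserves integrality, and it preserves the characteristic by Lemma 4.2. Its effect persists under further functors.

Well-order the morphisms of $\mathcal C$ and the pairs as in (b). Treat them one at a time, taking filtered colimits at limit ordinals. This gives an isometry $\mathcal C\to\mathcal C_1$. Repeat with $\mathcal C_1$, and so on, and let $\mathcal D=\operatorname{colim}_n\mathcal C_n$.

In $\mathcal D$ every morphism is split, and $X$ is a summand of $Y$ whenever $\rho(X)\le\rho(Y)$. Consequently objects of rank zero vanish, and objects of equal rank are isomorphic. In particular $\Sigma G\simeq G$.

Every object is a summand of some $G^n$. So $\mathcal D\simeq\operatorname{Perf}(E)$ for $E=\operatorname{End}(G)$, and $h\mathcal D\simeq\operatorname{proj}\pi_0E$. The properties just listed say that $E$ is a factor and that $\rho=\dim$. The last assertion follows from Lemma 5.1(2). ∎

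**Proof of Theorem B.** In parts 1 and 2, necessity is Lemma 5.1 and sufficiency is Proposition 5.2.

For part 3, base change preserves $\dim$ by Lemma 5.1(1). This gives one implication.

Conversely, suppose that $\Phi_1$ and $\Phi_2$ induce the same rank function. It is nonzero, so $E_1$ and $E_2$ have the same characteristic. Theorem A, Lemma 4.2 and Proposition 5.2 give a factor $E$ and isometries
$$\Psi_i\colon\operatorname{Perf}(E_i)\to\operatorname{Perf}(E)\qquad\text{with}\quad\Psi_1\Phi_1\simeq\Psi_2\Phi_2.$$
The object $\Psi_i(E_i)$ has dimension 1, so it is isomorphic to $E$. Hence $\Psi_i$ is a base change functor. If both $E_i$ are division algebras, all the rank functions involved are integral, and $E$ is a division algebra. ∎

**Corollary 5.3.** *The characteristics of $\Lambda$ correspond bijectively to the division $\Lambda$-algebras up to common extension. For $\Lambda=\mathbb Z$ or the sphere spectrum, they are the functions $\kappa_K(F)=\dim_{\pi_*K}\pi_*(K\otimes F)$, where:*

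- *$K$ is $\mathbb Q$ or some $\mathbb F_p$, if $\Lambda=\mathbb Z$;*
- *$K$ is a Morava K-theory $K(n)$ at some prime, with $0\le n\le\infty$, if $\Lambda$ is the sphere.*

*Proof.* The first statement is Theorem B for $\mathcal C=\operatorname{Perf}(\Lambda)$. Each $\kappa_K$ is a characteristic by the Künneth theorem.

Conversely, let $\kappa$ come from a division algebra $D$. Then $K\otimes D\ne0$ for some $K$ in the list. This is elementary over $\mathbb Z$. Over the sphere it is the nilpotence theorem [HS, Theorem 3] applied to the unit of $D$.

Now $K\otimes D$ is a nonzero sum of shifts of $K$, and also of $D$. So $\kappa$ and $\kappa_K$ vanish on the same morphisms, and $\mathcal A_\kappa=\mathcal A_{\kappa_K}$. By Lemma 4.1, both functions are the composition length in this category. ∎

**Example 5.4.** The condition in Theorem B can fail. On $\operatorname{Perf}(\mathbb Z)$, let $\rho(X)$ be the total length of $H_*(X\otimes^L\mathbb Z/p^2)$. Then $\rho(\mathbb Z)=\rho(\mathbb Z/p)=2$. Formula (1) would force multiplication by $p$ on $\mathbb Z$ to have $\kappa$-rank $\frac12$. So this integral rank function has no characteristic.

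## 6. Ordinary coefficients over a field

In this section $\Lambda=k$ is a field. We prove Theorem C by mapping every factor to a formal one.

**Lemma 6.1.** *Let $H$ be $k$ or a factor, and let $V$ be a graded vector space. Let $Q=H\langle V\rangle$ be the coproduct of $H$ with the free algebra on $V$. A rank function on $\operatorname{Perf}(Q)$ is determined by its values on morphisms between finite sums of shifts of $Q$.*

*Proof.* Call a summand of such a finite sum *finite projective*. The given values determine the ranks of morphisms between finite projectives. By (P2), it suffices to determine $\rho(z)$ for each $z\colon Q\to Z$ with $Z$ perfect.

The standard resolution over a tensor algebra is a fibre sequence
$$N=Z\otimes_kV\otimes_kQ\longrightarrow P=Z\otimes_HQ\longrightarrow Z.$$
Perfect modules over $k$ or $H$ are finite projective. So $N$ and $P$ are filtered colimits of finite projective $Q$-modules.

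The map $P\to Z$ is surjective on homotopy, so $z$ lifts to $z'\colon Q\to P$. If $e\colon Y\to Q$ is the fibre of $z$, then $z'e$ factors through $N$.

By compactness there are finite projectives $N_0\to N$ and $P_0\to P$, and morphisms
$$y\colon Y\to N_0,\qquad a\colon N_0\to P_0,\qquad z_0\colon Q\to P_0,$$
such that $a$ lifts $N_0\to P$, the map $z_0$ lifts $z'$, and $z_0e=ay$.

In the abelianisation,
$$\ker z=\operatorname{im}e\subseteq z_0^{-1}(\operatorname{im}a)\subseteq\ker z.$$
The last inclusion holds because $P_0\to Z$ kills $a$ and takes $z_0$ to $z$. Therefore
$$\rho(z)=\rho\bigl((z_0\ \ a)\colon Q\oplus N_0\to P_0\bigr)-\rho(a).\qquad∎$$

**Proposition 6.2.** *Every factor $E$ over $k$ admits an algebra map to $U[u^{\pm1}]$, where the $k$-algebra $U$ is a continuous ring. If $E$ is a division algebra, $U$ can be chosen to be a division ring.*

*Proof.* *Step 1: removing the differential.* We construct factors
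$$E=E_0\xrightarrow{j_0}E_1\xrightarrow{j_1}\cdots.$$
Write $H_n$ for $\pi_*E_n$ with zero differential; it is again a factor. We also construct algebra maps $s_n\colon H_n\to E_{n+1}$ with
$$\pi_*s_n=\pi_*j_n,\qquad s_n\circ\pi_*j_{n-1}\simeq j_n\circ s_{n-1}.\tag{4}$$
To start, put $H_{-1}=E_{-1}=k$ and let $j_{-1}$ and $s_{-1}$ be the unit map.

Given $E_n$, let $V$ be the graded vector space underlying $H_n$, and let $Q=H_{n-1}\langle V\rangle$. Define algebra maps
$$a\colon Q\to H_n,\qquad b\colon Q\to E_n.$$
On $H_{n-1}$ they are $\pi_*j_{n-1}$ and $s_{n-1}$ respectively. On $V$ they are chosen to induce the identity $V\to H_n$ on homotopy.

The ring $\pi_*Q$ is generated by $H_{n-1}$ and $V$, so $\pi_*a=\pi_*b$. The rank of a homogeneous matrix over a factor is computed in its homotopy ring. By Lemma 6.1, $a$ and $b$ therefore induce the same rank function on $\operatorname{Perf}(Q)$.

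Amalgamate $\operatorname{Perf}(H_n)$ and $\operatorname{Perf}(E_n)$ over $\operatorname{Perf}(Q)$, and apply Proposition 5.2. The image of $Q$ has dimension 1, so its endomorphism algebra is a factor $E_{n+1}$. We obtain algebra maps $s_n$ and $j_n$ with $s_na\simeq j_nb$. Restricting to $V$ and to $H_{n-1}$ gives (4).

By (4), the $s_n$ induce an equivalence
$$H_\infty=\operatorname{colim}H_n\longrightarrow\operatorname{colim}E_n.$$
So $E$ maps to $H_\infty$, which has zero differential. Its degree-zero part $U_0$ is a colimit of dimension rings along dimension-preserving maps, hence a dimension ring. Choose a unit $v$ of degree 1. Then $H_\infty=U_0[v^{\pm1};\tau]$, where $\tau(x)=vxv^{-1}$.

*Step 2: removing the twist.* The function $X\mapsto\sum_i\dim H_i(X)$ is a rank function on $\operatorname{Perf}(U_0)$. By (3), it is invariant under base change along $\tau$.

Apply Corollary 3.2 to this base change functor and the identity, and then apply Proposition 5.2. On $\pi_0$ of endomorphisms, we obtain a $k$-algebra map $j\colon U_0\to U_1$ to a dimension ring, and a unit $s\in U_1$ with
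$$s\,j(x)\,s^{-1}=j(\tau x).$$
The rules $x\mapsto j(x)$ and $v\mapsto su$ define a map $H_\infty\to U_1[u^{\pm1}]$.

*Step 3: completion.* The completion of a regular ring with respect to an extreme pseudo-rank function is a simple, complete regular ring [Go, Theorems 19.6 and 19.14]. By (3), $U_1$ has only one pseudo-rank function. So its completion $U$ is a continuous ring.

If $E$ is a division algebra, all the rank functions above are integral. Then $U_0$ and $U_1=U$ are division rings. ∎

**Proof of Theorem C.** Extend $\rho$ to the idempotent completion. Condition (1) holds because every perfect $k$-module is a sum of shifts of $k$. Apply Proposition 5.2, followed by base change along the map of Proposition 6.2. Conversely, a rank function obtained from a division ring is integral. ∎

## 7. Rings and unenhanced categories

Let $\mathcal B$ be a graded additive category with shifts, regarded as a dg category with zero differential. Recall that $\operatorname{Perf}(\mathcal B)$ is the idempotent completion of the category of twisted complexes $(X,\delta)$. Here $\delta$ is a strictly triangular homogeneous differential on $X$, so $\delta^2=0$.

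For rings, the following construction is due to Chuang and Lazarev [CL, §3].

**Lemma 7.1.** *Let $r$ be a function on the homogeneous morphisms of $\mathcal B$ that satisfies the Sylvester axioms apart from normalisation. Then*
$$\rho(X,\delta)=r(1_X)-2r(\delta)$$
*defines a rank function on $\operatorname{Perf}(\mathcal B)$ that agrees with $r$ on morphisms of $\mathcal B$. It is integral if $r$ is. Graded additive functors preserving $r$ induce isometries.*

*Proof.* The axioms imply $r(f+g)\le r(f)+r(g)$. They also imply Sylvester's inequality $r(f)+r(g)\le r(gf)+r(1)$, where $1$ is the identity of the middle object.

The second inequality gives $\rho\ge0$. The first shows that $\rho$ vanishes on contractible twisted complexes, where $1=\delta h+h\delta$. Additivity and $\Sigma$-invariance are clear.

If $f\colon P\to P'$ is a homotopy equivalence, its mapping cylinder is isomorphic to both $P\oplus\operatorname{cone}f$ and $P'\oplus\operatorname{cone}1_P$. So $\rho$ is homotopy invariant.

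The differential of a cone is block triangular, so
$$\rho(f)=r(\delta_{\operatorname{cone}f})-r(\delta_P)-r(\delta_{P'})\ge0$$
for every morphism $f\colon P\to P'$. This is the triangle inequality. The remaining assertions follow from these formulas and (P3). ∎

Applied to finitely generated graded free modules, the lemma attaches to a Sylvester rank function on $R$ a rank function $\rho$ on $\operatorname{Perf}(R)$ with $\rho(R)=1$.

**Proof of Theorem D.**

*Part 1.* By Proposition 5.2 there is an isometry $\operatorname{Perf}(R)\to\operatorname{Perf}(E)$ with $E$ a factor. It sends $R$ to an object isomorphic to $E$. So it induces a rank-preserving homomorphism from $R$ to the regular ring $\pi_0E$. Compose with the completion, as in Step 3 of Proposition 6.2.

*Part 2.* In a regular ring $p=pyp=p^2y$ for some $y$, so the condition is necessary.

Conversely, assume the condition, and let $M$ be the image of $R$ in $\mathcal A_\rho$. The endomorphisms $p$ and $p^2$ of $M$ have equal rank, hence equal kernels and equal images. So $M=M_p\oplus pM$, where $M_p=\ker p$. For every $N$ we obtain a decomposition
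$$M=\bigoplus_{p\le N}M_p\ \oplus\ M^{(N)}.$$
It is preserved by all endomorphisms of $M$, and the primes $p\le N$ act invertibly on $M^{(N)}$.

Letting matrices over $R$ act on the summands gives
$$\operatorname{rk}=\sum_{p\le N}\operatorname{rk}_p+\operatorname{rk}^{(N)},$$
a sum of unnormalised Sylvester rank functions. As $N\to\infty$, the functions $\operatorname{rk}^{(N)}$ decrease to another such function $\operatorname{rk}_0$. It satisfies $\operatorname{rk}_0(nA)=\operatorname{rk}_0(A)$ for all $n\ge1$.

Thus $\operatorname{rk}=\operatorname{rk}_0+\sum_p\operatorname{rk}_p$, where $\operatorname{rk}_p$ comes from $R/pR$ and $\operatorname{rk}_0$ comes from $R\otimes\mathbb Q$. By part 1, each nonzero $\operatorname{rk}_i$, once normalised, is induced from a regular ring $U_i$. The regular ring $\prod_iU_i$, with the rank function $\sum_i\operatorname{rk}_i(1)\operatorname{rk}_{U_i}$, then induces $\operatorname{rk}$.

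*Part 3.* Apply Theorem A over $\mathbb Z$ to the isometries $\operatorname{Perf}(R)\to\operatorname{Perf}(S_i)$. Let $G$ be the image of $R$ in the amalgam. We obtain rank-preserving homomorphisms $S_i\to\pi_0\operatorname{End}(G)$ that agree on $R$. Pull the Sylvester rank function given by (P1) back to $S_1\amalg_RS_2$. ∎

**Proof of Theorem E.** Simple categories and continuous rings are linear over a prime field, so $(*)$ is necessary. Functors to simple categories induce integral rank functions, and equivalent functors induce the same one.

*Existence.* Assume $(*)$, and let $k$ be $\mathbb F_p$ or $\mathbb Q$ accordingly. Let $\mathcal T^*$ be the graded category with morphism groups $\operatorname{Hom}(X,\Sigma^nY)$. Put $\mathcal B=\mathcal T^*\otimes_{\mathbb Z}k$, using the ordinary tensor product.

Condition $(*)$ gives $\rho(f+pg)=\rho(f)$ in the first case and $\rho(nf)=\rho(f)$ in the second. So $\rho$ is defined on the homogeneous morphisms of $\mathcal B$.

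Lemma 7.1 and Theorem C give an isometry $\operatorname{Perf}(\mathcal B)\to\operatorname{Perf}(E)$ with $E=U[u^{\pm1}]$. Here $U$ is a continuous ring, and it is a division ring if $\rho$ is integral. Restricting to $\mathcal T^*$ gives a graded functor. Equivalently, it gives an additive functor
$$\Phi\colon\mathcal T\to h\operatorname{Perf}(E)$$
with a natural isomorphism $\Phi\Sigma\cong\Sigma\Phi$. This functor preserves the ranks of morphisms.

Any such functor into the perfect modules over a factor is triangulated. Indeed, in the image of a triangle, consecutive maps compose to zero, and their ranks add up to the dimension of the middle object. Since $\dim$ is faithful, the associated long sequence of projective $\pi_0E$-modules is exact. Since $\pi_0E$ is regular, all its kernels are summands. The image of the triangle is therefore a direct sum of rotations of triangles $I\xrightarrow{\ \cong\ }I\to0\to\Sigma I$, so it is distinguished.

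This proves part 2 and the surjectivity in part 1.

*Uniqueness.* Let $\Phi_i\colon\mathcal T\to\mathcal S_i$ be functors to simple categories that induce the same nonzero rank function. Then both $\mathcal S_i$ are linear over the prime field $k$ determined by $(*)$. Lemma 7.1 gives isometries $\operatorname{Perf}(\mathcal B)\to\operatorname{Perf}(\mathcal S_i^*)$ between categories with integral rank functions.

Apply Theorem A and Proposition 5.2, and restrict to the $\mathcal S_i$. We obtain a division algebra $D$ and rank-preserving graded functors $\Psi_i\colon\mathcal S_i\to h\operatorname{Perf}(D)$, together with a graded natural isomorphism $\Psi_1\Phi_1\cong\Psi_2\Phi_2$. The $\Psi_i$ are triangulated by the argument just given, and $h\operatorname{Perf}(D)$ is simple. So $\Phi_1$ and $\Phi_2$ are equivalent. ∎
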